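\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{times, enumitem, hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[The Prandtl--Batchelor theorem for arbitrary steady flows]{The Prandtl--Batchelor theorem for arbitrary steady flows\\ on domains with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the vorticity of a steady planar Navier--Stokes flow is constant inside its eddies, up to an exponentially small error, without assuming uniform regularity, strong convergence or a particular pattern of streamlines. For flows driven by the tangential motion of smooth walls the result is unconditional: it holds for every solution, outside the set where the stream function is within $O(\nu^{1/4}\log(1/\nu))$ of a wall value. We also show that every weak $L^2$ inviscid limit has locally constant vorticity wherever its stream function avoids its boundary values. There the convergence is smooth and the vorticity gradient is $O(e^{-c/\sqrt\nu})$. Both theorems follow from a homogenization estimate for passive scalars in which the velocity enters only through its stream function and kinetic energy. Finally, for wall-driven flows whose stream function has one sign, we prove a uniform energy bound and strong convergence along subsequences to weak Euler solutions of this form.
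\end{abstract}

\maketitle

In the 1904 lecture that introduced the boundary layer, Ludwig Prandtl \cite{P04} observed that a steady planar flow of small viscosity should have uniform vorticity in any region of closed streamlines. The argument was given by Batchelor \cite{B56}, see also Feynman \& Lagerstrom \cite{FL56}. Whatever the viscosity $\nu>0$, the vorticity $\omega^\nu$ satisfies
\be\label{batchelor}
\oint_{S}\partial_n\omega^\nu\,dl=0
\ee
on each closed streamline $S$. Suppose that, as $\nu\to0$, the flow converges smoothly to an Euler flow with nested streamlines and vorticity $F(\psi)$, where $\psi$ is the stream function. Then \eqref{batchelor} becomes $F'(\psi)\oint_S|u|\,dl=0$, so $F$ is constant.

Computations of steady flow in a driven cavity support this conclusion \cite{Bu66}. It is the basis of Batchelor's model of the wake of a bluff body \cite{B56b}, and the same reasoning is used to explain the expulsion of magnetic flux from eddies \cite{W66} and the homogenization of potential vorticity in ocean gyres \cite{RY82}.

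On a domain with walls, however, the argument assumes the part that is hard to verify. Boundary layers can separate and carry unbounded vorticity into the bulk, and no general estimate gives even strong compactness of the velocity. The determination of the inviscid limit of steady solutions appears in Yudovich's list of open problems \cite{Y03}.

Rigorous work has gone in two directions. The first constructs particular solutions of the predicted form. Fei, Gao, Lin \& Tao \cite{FGLT23,FGLT24} did so on a disk and on an annulus for wall velocities close to a rigid rotation, and Jia \& Tao \cite{JT26} consider a periodic channel. Drivas, Iyer \& Nguyen \cite{DIN24} construct the boundary layer which selects the value of the constant, in the spirit of \cite{FL56,Wo57}. The second direction classifies limits which are assumed to be regular. The closest result known to us is due to Gui, Xie \& Xu \cite{GXX26}, who dispense with nested streamlines and show that a classical Euler flow which is a strong interior limit of steady viscous flows in a bounded domain has constant vorticity.\footnote{We have not been able to recheck the exact mode of convergence required in \cite{GXX26}. No result of that paper is used here.} To our knowledge, it has remained open whether the Prandtl--Batchelor conclusion holds for \emph{all} steady solutions, with nothing assumed about their regularity in the limit. In this note we prove that it does.

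Throughout, $\Omega\subset\Rr^2$ is a bounded domain whose boundary consists of $m+1$ disjoint Jordan curves $\Gamma_0,\dots,\Gamma_m$. The steady Navier--Stokes equations are
\begin{align}
u\cdot\nabla u+\nabla p&=\nu\Delta u,\qquad \text{in}\ \Omega,\label{NS}\\
\nabla\cdot u&=0,\qquad\quad\ \ \text{in}\ \Omega.\label{div}
\end{align}
We consider flows with a single-valued stream function, so that $u=\nabla^\perp\psi:=(-\partial_2\psi,\partial_1\psi)$ and $\omega=\Delta\psi$. This is automatic if $m=0$ or if the walls are impermeable. In terms of the Bernoulli function $\Phi=p+\frac12|u|^2$, equation \eqref{NS} reads
\be\label{bern}
\nabla\Phi=\omega\nabla\psi+\nu\nabla^\perp\omega .
\ee
It is useful to forget that $\omega$ and $\psi$ are related, and to study a scalar $\theta$ with diffusivity $\kappa(x)>0$ such that
\be\label{conj}
\nabla\Phi=\theta\nabla\psi+\kappa\nabla^\perp\theta,\qquad\text{in}\ \Omega,
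\ee
for some function $\Phi$. The curl of \eqref{conj} is the advection--diffusion equation
\be\label{AD}
u\cdot\nabla\theta=\nabla\cdot(\kappa\nabla\theta).
\ee
For $m=0$ the two are equivalent. For $m\geq1$, \eqref{conj} says in addition that no net flux of $\theta$ crosses any closed curve. We write $\osc_A\theta=\sup_A\theta-\inf_A\theta$. Our first theorem is the linear estimate behind the others.

\begin{thm}\label{thm:scalar}
Let $\psi,\theta,\Phi$ and $\kappa>0$ be smooth in $\Omega$ and satisfy \eqref{conj}, with $\psi$ continuous on $\ol\Omega$. Let $E\subset\Omega$ be compact and connected, and set $h(x)=\dist(\psi(x),\psi(E))$. Assume that $h\geq s$ on $\partial\Omega$ for some $s>0$, and let $W$ be the component of $\{h<s\}$ containing $E$. Then
\be\label{main}
\osc_E\theta\leq 3\exp\left(-\frac1{200}\sqrt{\frac{s^3}{(m+1)Q}}\right)\osc_W\theta,
\qquad Q:=\int_{\{0<h<s\}}\kappa|u|^2dx.
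\ee
\end{thm}

\begin{rem}
For $\kappa=\nu$ and bounded kinetic energy, the factor in \eqref{main} is $O(e^{-c/\sqrt\nu})$. The power of $\nu$ is optimal. Take the rigid rotation $u=x^\perp$ of the unit disk and, in polar coordinates, $\theta={\rm Re}\,[e^{i\varphi}I_1(r\sqrt{i/\nu})]$, where $I_1$ is the modified Bessel function. The oscillations of $\theta$ on $\{r\leq1/2\}$ and on $\{r\le1\}$ have ratio $\exp(-(1+o(1))/\sqrt{8\nu})$. For a \emph{fixed} smooth cellular flow, layers of width $\sqrt\nu$ were found by Childress \cite{C79} and justified by Novikov, Papanicolaou \& Ryzhik \cite{NPR05}. In \eqref{main} no derivative of $u$ appears, and $\psi$ may have any number of critical points of any type. This is what allows us to apply it to a velocity that depends on $\nu$ in an unknown way.
\end{rem}

\begin{rem}
Theorem \ref{thm:scalar} also covers axisymmetric flow without swirl. If $ru_z=\partial_r\psi$, $ru_r=-\partial_z\psi$ and $\xi=(\partial_zu_r-\partial_ru_z)/r$, then in the meridional $(r,z)$ half-plane the momentum equation is
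\[
\nabla\big(-p-\tfrac12|u|^2\big)=\xi\nabla(\psi+2\nu z)+\nu r\nabla^\perp\xi .
\]
This is \eqref{conj} with $\kappa=\nu r$ and stream function $\psi+2\nu z$. Thus \eqref{main} holds for $\xi$, the quantity which Batchelor \cite{B56} predicted to be uniform in this geometry.
\end{rem}

We turn to flows driven by the motion of smooth walls,
\be\label{bc}
u=g\quad\text{on}\ \partial\Omega,\qquad g\in C^\infty(\partial\Omega;\Rr^2),\qquad g\cdot\hat n=0,
\ee
where $\hat n$ is the outward unit normal. Weak solutions $u\in H^1(\Omega)$ of \eqref{NS}, \eqref{div}, \eqref{bc} exist for all $\nu>0$ and are smooth on $\ol\Omega$, see \cite[Chapter IX]{G11}. They are not known to be unique for small $\nu$. The stream function is constant on each wall. The next theorem applies to every solution.

\begin{thm}\label{thm:wall}
Let $\partial\Omega$ be smooth and $0<\nu\leq1$. Let $u$ be any solution of \eqref{NS}, \eqref{div}, \eqref{bc}, and let $\Sigma=\psi(\partial\Omega)$ be the finite set of wall values of its stream function. There are constants $c,C>0$, depending only on $\Omega$ and $g$, such that $M:=1+\|\omega\|_{L^1(\Omega)}\leq C\nu^{-1/2}$ and the following holds. For every $s>0$ and every connected component $E$ of $\{x\in\Omega:\dist(\psi(x),\Sigma)\geq s\}$,
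\be\label{wallest}
\osc_E\omega\leq C\nu^{-4}\exp\left(-\frac{cs}{\sqrt{\nu M}}\right).
\ee
In particular, after a change of $c$, we have $\osc_E\omega\leq C\nu^{-4}\exp(-cs\nu^{-1/4})$.
\end{thm}

\begin{rem}
The right side of \eqref{wallest} is smaller than any prescribed power of $\nu$ once $s\geq A\nu^{1/4}\log(2/\nu)$ with $A$ large. If the total vorticity $M$ stays bounded, $s\geq A\nu^{1/2}\log(2/\nu)$ suffices, which is Prandtl's thickness up to the logarithm. A single component $E$ may contain several vortices separated by saddle points. All of them then have the same vorticity.

For $m=0$ this describes the whole stream function. Normalize $\Sigma=\{0\}$ and take $s=A\nu^{1/4}\log(2/\nu)$. On each component $E$ of $\{|\psi|>s\}$, let $\omega_E$ be any value of $\omega$ in $E$, and let $w_E\in H_0^1(E)$ solve $-\Delta w_E=1$. Extend $w_E$ by zero. The maximum principle gives
\[
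\Big\|\psi+\sum_E\omega_Ew_E\Big\|_{L^\infty(\Omega)}\leq C\nu^{1/4}\log(2/\nu).
\]
\end{rem}

We next identify inviscid limits. Here the boundary need not be smooth and no condition is placed on the tangential velocity, so that corners, discontinuous wall velocities and slip conditions are all allowed. The index $\nu$ runs through a sequence tending to zero.

\begin{thm}\label{thm:limit}
Let $u^\nu=\nabla^\perp\psi^\nu$ be smooth solutions of \eqref{NS}--\eqref{div} in $\Omega$, with $\psi^\nu\in C(\ol\Omega)\cap H^1(\Omega)$. Assume that
\be\label{hyp}
\psi^\nu\rightharpoonup\psi\ \text{ weakly in }H^1(\Omega),\qquad \psi^\nu|_{\partial\Omega}\to\psi_b\ \text{ uniformly},
\ee
and set $u=\nabla^\perp\psi$ and $\Sigma=\psi_b(\partial\Omega)$. Then there is an open set $\mathcal U\subset\Omega$ such that
\begin{enumerate}[label=(\roman*)]
\item $\psi$ is smooth and omits $\Sigma$ in $\mathcal U$, while $\psi\in\Sigma$ almost everywhere in $\Omega\setminus\mathcal U$. If $\psi$ is continuous, then $\mathcal U=\{\psi\notin\Sigma\}$;
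\item the vorticity $\omega=\Delta\psi$ is constant on each connected component of $\mathcal U$;
\item $u^\nu\to u$ in $C^\infty_{loc}(\mathcal U)$. Moreover, for each compact $K\subset\mathcal U$ there is $c>0$ such that, for every $k$,
\be\label{gradest}
\|\nabla\omega^\nu\|_{C^k(K)}\leq e^{-c/\sqrt\nu}\qquad\text{for all sufficiently small }\nu.
\ee
\end{enumerate}
If $\Sigma$ is finite, as it is for impermeable walls, then $u=0$ almost everywhere outside $\mathcal U$. If in addition $\psi\in C^2(\Omega)$, then $\omega$ is constant on all of $\Omega$.
\end{thm}

\begin{rem}
For impermeable Lipschitz walls, normalize $\psi^\nu=0$ on $\Gamma_0$. Then \eqref{hyp} is equivalent to the weak convergence of $u^\nu$ in $L^2(\Omega)$. Thus every sequence with bounded energy has a subsequence to which the theorem applies. A vortex sheet or a jump of vorticity can survive in the limit only where the stream function takes a wall value. The last assertion contains the classification of classical limits discussed above, now under weak convergence alone.
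\end{rem}

\begin{rem}
Theorem \ref{thm:limit} is local, and so applies to the closed eddies of a wake or of a flow with inflow and outflow. Suppose that $\psi^\nu\rightharpoonup\psi$ in $H^1$ on a neighborhood of the closure of a smooth subdomain $\Omega$, and let $\Omega^\rho$ be the parallel domain at signed distance $\rho$. The one-dimensional Sobolev inequality gives, for small $\rho_0$,
\[
\int_{-\rho_0}^{\rho_0}\|\psi^\nu-\psi\|^2_{L^\infty(\partial\Omega^\rho)}d\rho\leq C\|\psi^\nu-\psi\|_{L^2}\|\psi^\nu-\psi\|_{H^1}\to0 .
\]
Along a subsequence, \eqref{hyp} therefore holds on $\Omega^\rho$ for almost every small $\rho$.
\end{rem}

Theorem \ref{thm:wall} requires no bound on the energy, while Theorem \ref{thm:limit} does. Our last theorem supplies this bound when the wall streamline does not enter the fluid, as in the configuration considered by Prandtl and Batchelor.

\begin{thm}\label{thm:onecell}
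Let $\Omega$ be smooth and simply connected. Let $u^\nu=\nabla^\perp\psi^\nu$ solve \eqref{NS}, \eqref{div}, \eqref{bc}, with $\psi^\nu=0$ on $\partial\Omega$ and $\psi^\nu\geq0$ in $\Omega$. Then
\be\label{cubic}
\int_\Omega\psi^\nu\big(|\omega^\nu|^2+2|\nabla u^\nu|^2\big)dx=\int_{\partial\Omega}|g|^3dl,
\qquad \|u^\nu\|_{L^4(\Omega)}\leq C_\Omega\|g\|_{L^3(\partial\Omega)}.
\ee
Every sequence $\nu\to0$ has a subsequence along which $u^\nu\to u=\nabla^\perp\psi$ strongly in $L^2(\Omega)$ and $\psi^\nu\to\psi$ uniformly. The limit is a weak steady Euler solution, and conclusions (ii) and (iii) of Theorem \ref{thm:limit} hold with $\mathcal U=\{\psi>0\}$.
\end{thm}

\begin{rem}
These theorems do not determine the shapes of the eddies or the values of the constants, and they do not exclude a stagnant limit. Those questions depend on the boundary layers. We also do not prove a uniform energy bound for wall-driven flows whose stream function changes sign.
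\end{rem}

Our first step uses a wall cutoff, as in the work of Drivas \& Nguyen \cite{DN18} on Onsager's conjecture in bounded domains, which builds on Bardos \& Titi \cite{BT18}. They multiply a quadratic balance law by a cutoff $\zeta$ that vanishes near the wall. The price is an inertial boundary production term, which is controlled by the velocity normal to the level sets of $\zeta$. The thickness of the cutoff layer is then matched to the viscosity. In \cite{DN18} the cutoff is a function of the distance to the wall, and the normal velocity is small by hypothesis. For a steady planar flow we can measure the distance to the wall with the stream function instead. The normal velocity then vanishes identically and no hypothesis is needed. The remaining, viscous, production bounds the scalar dissipation inside a closed streamline by the oscillation slightly farther out.

We combine this with a bound in the opposite direction. If the scalar oscillates inside, two of its level curves must cross the same band of streamlines. The fluid passes through both, and only diffusion can change its value on the way. Comparing the two bounds shows that the oscillation drops by a fixed factor across each band of width comparable to $\sqrt\nu$, and iteration gives \eqref{main}. Cutoffs depending on the stream function appear in the linear theory of \cite{NPR05}. The monotonicity of $\Phi-k\psi$ along the curves $\{\omega=k\}$ is due to Amick \cite{A88}, and the selection of good level curves by the coarea formula is in the spirit of Korobkov, Pileckas \& Russo \cite{KPR15}.

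Sections \ref{sec1}, \ref{sec2}, \ref{sec3} and \ref{sec4} contain the proofs of Theorems \ref{thm:scalar}, \ref{thm:wall}, \ref{thm:limit} and \ref{thm:onecell}, in this order.

\section{Proof of Theorem \ref{thm:scalar}}\label{sec1}

We may assume that $Q$ and $\osc_W\theta$ are finite. Write $\psi(E)=[a,b]$. On $\{h>0\}$ the function $h$ is smooth, with $|\nabla h|=|u|$ and $u\cdot\nabla h=0$. Call $t\in(0,s)$ \emph{regular} if $a-t$ and $b+t$ are regular values of $\psi$ in $\Omega$. By Sard's theorem almost every $t$ is regular.

For regular $t$, let $W_t$ be the component of $\{h<t\}$ containing $E$. Since $h\geq s$ on $\partial\Omega$, this is a smoothly bounded domain with $\ol{W_t}\subset\Omega$. Its complement in $\Rr^2$ has finitely many components. Each is bounded by one smooth Jordan curve, on which $h=t$ and hence $\psi$ is constant. Let $K_j(t)$ be the component which contains $\Gamma_j$. It also contains the part of $\Rr^2\setminus\Omega$ bounded by $\Gamma_j$. Different $j$ may give the same set. Define
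\be
S_j(t)=\partial K_j(t),\qquad V_t=\Rr^2\setminus\bigcup_{j=0}^mK_j(t).
\ee
In words, $V_t$ is obtained from $W_t$ by filling the holes which contain no wall. It is connected, contains $E$, has compact closure in $\Omega$, and is bounded by the closed streamlines $S_j(t)$. If $t<t'$ are regular, then $\ol{W_t}\subset W_{t'}$, and therefore
\be\label{nest}
K_j(t')\subset{\rm int}\,K_j(t),\qquad \ol{V_t}\subset V_{t'},\qquad \big|\psi|_{S_j(t')}-\psi|_{S_j(t)}\big|\geq t'-t.
\ee
The last inequality holds because $h$ is a $1$-Lipschitz function of $\psi$.

Now fix $t,\delta>0$ such that $t$, $t+3\delta$ and $t+4\delta$ are regular, and put
\be
o_-=\osc_{V_t}\theta,\qquad o_+=\osc_{V_{t+4\delta}}\theta,\qquad
q=\int_{\{t<h<t+4\delta\}}\kappa|u|^2dx,\qquad D=\int_{V_{t+3\delta}}\kappa|\nabla\theta|^2dx.
\ee
We will show that
\be\label{contraction}
o_-^2\leq\frac{24(m+1)\,q}{\delta^3}\,o_+^2 .
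\ee
We may assume $o_->0$, so that $D>0$.

\subsection{Estimate for the localized dissipation}

Let $\zeta$ be Lipschitz with compact support in $\Omega$, and let $\bar\theta$ be a constant. Multiplying \eqref{AD} by $\zeta^2(\theta-\bar\theta)$ gives the localized balance
\be\label{balance}
\int_\Omega\kappa\zeta^2|\nabla\theta|^2dx=\int_\Omega(\theta-\bar\theta)^2\,\zeta\,u\cdot\nabla\zeta\,dx-2\int_\Omega\kappa\zeta(\theta-\bar\theta)\nabla\theta\cdot\nabla\zeta\,dx.
\ee
The first term on the right is the inertial boundary production. We take $\zeta=1$ on $V_{t+3\delta}$, $\zeta=0$ outside $V_{t+4\delta}$, and
\[
\zeta=\min\Big\{1,\frac{(t+4\delta-h)_+}{\delta}\Big\}\qquad\text{on}\ V_{t+4\delta}\setminus V_{t+3\delta}.
\]
The three definitions match, since $h=\tau$ on $\partial V_\tau$. Thus $\zeta$ is Lipschitz and, almost everywhere,
\[
u\cdot\nabla\zeta=0,\qquad |\nabla\zeta|\leq\delta^{-1}|u|\,\mathbf 1_{\{t+3\delta<h<t+4\delta\}}.
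\]
So the inertial production vanishes. Choose $\bar\theta$ with $|\theta-\bar\theta|\leq o_+/2$ on $V_{t+4\delta}$. By \eqref{balance} and the Cauchy--Schwarz inequality,
\be\label{Dest}
D\leq\int_\Omega\kappa\zeta^2|\nabla\theta|^2dx\leq4\int_\Omega\kappa(\theta-\bar\theta)^2|\nabla\zeta|^2dx\leq\frac{q\,o_+^2}{\delta^2}.
\ee

\subsection{Estimate along streamlines}

Set
\[
L(\tau)=\int_{\{h=\tau\}\cap V_{t+3\delta}}\kappa|\nabla\theta|\,dl .
\]
The coarea formula, the Cauchy--Schwarz inequality and \eqref{Dest} give $\int_t^{t+3\delta}L(\tau)d\tau\leq\sqrt{Dq}\leq q\,o_+/\delta$. Hence there are regular values
\be\label{taus}
\tau_1\in(t,t+\delta),\quad\tau_2\in(t+2\delta,t+3\delta)\qquad\text{with}\qquad L(\tau_1),\,L(\tau_2)\leq\frac{q\,o_+}{\delta^2}.
\ee
By \eqref{nest}, each curve $S_j(\tau_i)$ lies in $V_{t+3\delta}$. Since $\psi$ is constant on it, \eqref{conj} shows that the tangential derivative of $\Phi$ is at most $\kappa|\nabla\theta|$ in absolute value. Therefore
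\be\label{Phiosc}
\osc_{S_j(\tau_i)}\Phi\leq L(\tau_i),\qquad i=1,2,\quad 0\leq j\leq m.
\ee

\subsection{Estimate along level curves of the scalar}

Let $k$ be a regular value of $\theta$. Orient the curves forming $\{\theta=k\}$ by $\nabla^\perp\theta$. Along them, \eqref{conj} gives
\be\label{amick}
\frac{d}{dl}(\Phi-k\psi)=\kappa|\nabla\theta|>0.
\ee
As $\Phi$ and $\psi$ are single-valued, none of these curves is closed. Each component of $\{\theta=k\}$ is thus a properly embedded line, and leaves every compact subset of $\Omega$.

Set
\[
\Lambda(k)=\int_{\{\theta=k\}\cap V_{t+3\delta}}\kappa|\nabla\theta|\,dl,
\]
so that $\int_\Rr\Lambda(k)dk=D$ by the coarea formula. Since $V_t$ is connected, $\theta(V_t)$ is an interval of length $o_-$. Let $Z$ be the set of regular values $k\in\theta(V_t)$ with
\be\label{goodk}
\Lambda(k)\leq 2D/o_- .
\ee
By Sard's theorem and Chebyshev's inequality, $Z$ has measure at least $o_-/2$.

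For each $k\in Z$, start at a point of $V_t$ where $\theta=k$ and follow the level curve until it first meets $\partial V_{\tau_2}$. This gives an arc $\gamma_k\subset\ol{V_{\tau_2}}\subset V_{t+3\delta}$ which ends at a point $y_2(k)\in S_j(\tau_2)$, for some $j=j(k)$. By \eqref{nest}, the arc starts outside $K_j(\tau_1)$ and ends inside it. So it also contains a point $y_1(k)\in S_j(\tau_1)$.

The index $j(k)$ takes at most $m+1$ values. One of its level sets in $Z$ therefore has outer measure, and hence diameter, at least $o_-/(2(m+1))$. We can thus find $k,k'\in Z$ with
\be\label{ksep}
j(k)=j(k')=:j,\qquad |k-k'|\geq\frac{o_-}{4(m+1)}.
\ee
Let $\sigma=\psi|_{S_j(\tau_2)}-\psi|_{S_j(\tau_1)}$. By \eqref{nest} and \eqref{taus}, $|\sigma|\geq\delta$. Integrating \eqref{amick} along $\gamma_k$, we obtain
\[
\big|\Phi(y_2(k))-\Phi(y_1(k))-k\sigma\big|\leq\Lambda(k),
\]
and likewise for $k'$. Subtract these two relations and use \eqref{Phiosc} on the two streamlines. The values of $\Phi$ drop out, and we are left with
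\be\label{loop}
|k-k'|\,|\sigma|\leq\Lambda(k)+\Lambda(k')+L(\tau_1)+L(\tau_2).
\ee
Insert \eqref{ksep}, \eqref{goodk}, \eqref{taus} and \eqref{Dest}. Since $o_-\leq o_+$, the result is
\[
\frac{o_-\,\delta}{4(m+1)}\leq\frac{4D}{o_-}+\frac{2q\,o_+}{\delta^2}\leq\frac{6q\,o_+^2}{o_-\,\delta^2}.
\]
This proves \eqref{contraction}.

\subsection{Iteration across the layers}

Note that $Q>0$, since $h$ takes all values in $(0,s)$. Put $R=\sqrt{s^3/((m+1)Q)}$ and $N=\lfloor R/200\rfloor$. If $N=0$, then $3e^{-R/200}>1$ and \eqref{main} is trivial. Otherwise choose
\[
\delta\in\Big(\frac s{6N},\frac s{5N}\Big)
\]
such that $\delta,2\delta,\dots,(4N+1)\delta$ are all regular. Almost every $\delta$ in the interval has this property. Apply \eqref{contraction} at $t_n=(4n+1)\delta$ for $n=0,\dots,N-1$. The bands $\{t_n<h<t_{n+1}\}$ are disjoint, so the corresponding numbers $q_n$ satisfy $\sum_nq_n\leq Q$. By the inequality of arithmetic and geometric means, and since $24\cdot6^3=72^2$,
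\[
\osc_E\theta\leq\osc_{V_{t_0}}\theta\leq\left(\frac{24(m+1)Q}{N\delta^3}\right)^{N/2}\osc_{V_{t_N}}\theta\leq\left(\frac{72N}{R}\right)^N\osc_{V_{t_N}}\theta .
\]
Now $72N/R\leq0.36<e^{-1}$ and $e^{-N}\leq3e^{-R/200}$. Finally $\partial V_{t_N}\subset W$, so the maximum principle for \eqref{AD} gives $\osc_{V_{t_N}}\theta\leq\osc_W\theta$. This proves \eqref{main}. \qed

\section{Proof of Theorem \ref{thm:wall}}\label{sec2}

By \eqref{bern}, Theorem \ref{thm:scalar} applies with $\theta=\omega$ and $\kappa=\nu$. We need bounds on $\osc_\Omega\omega$ and on $Q$, and crude ones suffice. Constants in this section depend only on $\Omega$ and $g$.

\subsection{Estimate for the dissipation}

We recall the standard argument, which lifts the wall velocity into a layer of width $O(\nu)$ as in \cite{K84,DC92}. Let $d(x)$ be the distance to $\partial\Omega$, let $\pi(x)$ be the nearest boundary point, and let $\Omega_\ve=\{x\in\Omega:d(x)<\ve\}$. Since $g$ is tangential, $g=g_0\nabla^\perp d$ on $\partial\Omega$ for a smooth scalar $g_0$. Fix a smooth function $\eta$ with $\eta(0)=1$ and $\eta=0$ on $[1,\infty)$. For small $\ve$ put
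\[
v=\nabla^\perp\big[\eta(d/\ve)\,d\,(g_0\circ\pi)\big].
\]
This field is divergence-free, equals $g$ on $\partial\Omega$ and vanishes outside $\Omega_\ve$. It satisfies $|v|\leq C$ and $|\nabla v|\leq C/\ve$. The difference $w=u-v$ vanishes on the wall, so $\|w\|_{L^2(\Omega_\ve)}\leq C\ve\|\nabla w\|_{L^2}$. Testing \eqref{NS} with $w$, we find
\begin{align*}
\nu\|\nabla w\|_{L^2}^2&=-\nu\int_\Omega\nabla v:\nabla w\,dx-\int_\Omega\big((w+v)\cdot\nabla v\big)\cdot w\,dx\\
&\leq C\nu\ve^{-1/2}\|\nabla w\|_{L^2}+C\ve\|\nabla w\|_{L^2}^2+C\ve^{1/2}\|\nabla w\|_{L^2}.
\end{align*}
Taking $\ve$ to be a small multiple of $\nu$ yields
\be\label{H1}
\|u\|_{H^1(\Omega)}\leq C\nu^{-1/2},\qquad\text{and hence}\qquad M\leq C\nu^{-1/2}.
\ee

\subsection{Estimate for the maximal vorticity}

Cattabriga's estimate for the Stokes system in a smooth bounded domain \cite[Theorem IV.6.1]{G11} gives, for $1<r<\infty$,
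\[
\|u\|_{W^{2,r}}\leq C_r\big(\nu^{-1}\|u\cdot\nabla u\|_{L^r}+1\big).
\]
By \eqref{H1}, $\|u\cdot\nabla u\|_{L^{3/2}}\leq\|u\|_{L^6}\|\nabla u\|_{L^2}\leq C\nu^{-1}$. Thus $\|\nabla u\|_{L^6}\leq C\|u\|_{W^{2,3/2}}\leq C\nu^{-2}$. It follows that $\|u\cdot\nabla u\|_{L^3}\leq\|u\|_{L^6}\|\nabla u\|_{L^6}\leq C\nu^{-5/2}$, and so
\be\label{sup}
\|\omega\|_{L^\infty}\leq C\|u\|_{W^{2,3}}\leq C\nu^{-4}.
\ee

\subsection{Estimate for the energy in a band of streamlines}

Let $E$ be as in the theorem. It is compact and connected, and $h=\dist(\psi,\psi(E))\geq s$ on $\partial\Omega$. With $\psi(E)=[a,b]$, we have $\{0<h<s\}=\{\psi\in J\}$ for $J=(a-s,a)\cup(b,b+s)$. Let $T(y)=|J\cap(-\infty,y)|$, so that $0\leq T\leq2s$. Then
\[
\int_{\{\psi\in J\}}|u|^2dx=\int_\Omega\nabla T(\psi)\cdot\nabla\psi\,dx=\int_{\partial\Omega}T(\psi)\,\partial_{\hat n}\psi\,dl-\int_\Omega T(\psi)\,\omega\,dx\leq CsM .
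\]
Hence $Q\leq C\nu sM$ and $s^3/Q\geq cs^2/(\nu M)$. Now \eqref{main} and \eqref{sup} give \eqref{wallest}. The last assertion of the theorem follows from \eqref{H1}. \qed

\section{Proof of Theorem \ref{thm:limit}}\label{sec3}

Let $\mathcal E\geq1$ be an upper bound for $\int_\Omega|u^\nu|^2dx$. As no boundary condition is available, we first replace \eqref{sup} by an interior bound that uses only the energy.

\subsection{Estimate for the interior vorticity}

\begin{lemma}\label{lem:int}
Let $u$ be a smooth solution of \eqref{NS}--\eqref{div} in a neighborhood of $\ol{B_r(x)}$, and let $U=\|u\|_{L^2(B_r(x))}$. Then $|\omega(x)|\leq Cr^{-2}(U+\nu^{-2}U^3)$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
The rescaling $u\mapsto ru(x+r\,\cdot)$ preserves both $\nu$ and $U$, so we may take $x=0$ and $r=1$. Put $H(\rho)=\|u\|_{H^2(B_\rho)}$. Let $\frac12\leq\rho<\rho'\leq1$ and $\ell=\rho'-\rho$. Use \eqref{balance} with $\theta=\omega$, $\bar\theta=0$, $\kappa=\nu$ and a radial cutoff which equals one on $B_{\rho+\ell/2}$ and is supported in $B_{\rho'}$. This gives
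\[
\|\nabla\omega\|^2_{L^2(B_{\rho+\ell/2})}\leq C\ell^{-2}\|\omega\|^2_{L^2(B_{\rho'})}+C\nu^{-1}\ell^{-1}U\|\omega\|^2_{L^4(B_{\rho'})}.
\]
The Gagliardo--Nirenberg inequalities give
\[
\|\omega\|_{L^2(B_{\rho'})}\leq CU^{1/2}H(\rho')^{1/2},\qquad \|\omega\|_{L^4(B_{\rho'})}\leq CU^{1/4}H(\rho')^{3/4}.
\]
Since $\Delta u=\nabla^\perp\omega$, the interior estimate for the Laplacian and Young's inequality now yield
\begin{align*}
H(\rho)&\leq C\ell^{-2}U+C\ell^{-1}U^{1/2}H(\rho')^{1/2}+C\nu^{-1/2}\ell^{-1/2}U^{3/4}H(\rho')^{3/4}\\
&\leq\tfrac12H(\rho')+C\ell^{-2}(U+\nu^{-2}U^3).
\end{align*}
Iterate this along the radii $\rho_n=1-\frac12(\frac34)^n$. Because $\frac12(\frac43)^2<1$ and $H(1)<\infty$, we obtain $H(\frac12)\leq C(U+\nu^{-2}U^3)$. By Fubini's theorem there is $\rho\in(\frac14,\frac12)$ with $\|\omega\|_{H^1(\partial B_\rho)}\leq CH(\frac12)$. This bounds $\omega$ on $\partial B_\rho$, and the maximum principle bounds it at the center.
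\end{proof}

\subsection{Selection of a circle}

Let $\mu(x,r)$ and $\mu^\nu(x,r)$ be the averages of $\psi$ and $\psi^\nu$ over $\partial B_r(x)$. For $\rho<r$,
\be\label{slow}
|\mu(x,r)-\mu(x,\rho)|\leq\Big(\frac1{2\pi}\log\frac r\rho\Big)^{1/2}\|\nabla\psi\|_{L^2(B_r(x))},
\ee
and the same holds for $\mu^\nu$. Define
\be
\mathcal U=\Big\{x\in\Omega:\ \limsup_{r\to0}\dist(\mu(x,r),\Sigma)>0\Big\}.
\ee
Fix $x\in\mathcal U$, and let $s>0$ be such that this upper limit exceeds $6s$. Below, constants may depend on $x$, $s$, $\Omega$ and the sequence, but not on $\nu$.

Choose $\lambda>1$ with $2\pi\mathcal E/\log\lambda\leq s^2$. The last factor in \eqref{slow} tends to zero with $r$. So we can fix $r$ such that $\ol{B_r(x)}\subset\Omega$ and
\[
\dist(\mu(x,r),\Sigma)>6s,\qquad|\mu(x,\rho)-\mu(x,r)|\leq s\quad\text{for}\ \rho\in[r/\lambda,r].
\]
By \eqref{hyp} and the equicontinuity provided by \eqref{slow}, $\mu^\nu(x,\cdot)\to\mu(x,\cdot)$ uniformly on $[r/\lambda,r]$. As in the Courant--Lebesgue lemma, the Cauchy--Schwarz inequality on circles gives
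\[
\int_{r/\lambda}^r\big(\osc_{\partial B_\rho(x)}\psi^\nu\big)^2\,\frac{d\rho}\rho\leq2\pi\mathcal E .
\]
There is therefore a circle $E^\nu=\partial B_{\rho_\nu}(x)$, with $\rho_\nu\in[r/\lambda,r]$, on which the oscillation of $\psi^\nu$ is at most $s$. For small $\nu$ we then have $|\psi^\nu-\mu(x,r)|\leq3s$ on $E^\nu$, while all boundary values of $\psi^\nu$ lie within $s$ of $\Sigma$. Hence
\be\label{gap}
\dist\big(\psi^\nu(E^\nu),\psi^\nu(\partial\Omega)\big)\geq2s .
\ee

\subsection{Estimate for the distance to the wall}

Let $W^\nu$ be the set $W$ of Theorem \ref{thm:scalar} associated with $\psi^\nu$, $E^\nu$ and $s$. By \eqref{gap}, the values of $\psi^\nu$ on $W^\nu$ differ from all of its boundary values by at least $s$. Put $d_0=\min\{r/\lambda,\frac12\min_j\diam\Gamma_j\}$. We claim that
\be\label{far}
\dist(W^\nu,\partial\Omega)\geq d_0\exp(-2\pi\mathcal E/s^2).
\ee
Suppose that $z\in W^\nu$ and $y\in\Gamma_j$ satisfy $|z-y|=\ve<d_0$. Both $W^\nu$ and $\Gamma_j$ are connected and have diameter at least $2d_0$. So each circle $\partial B_\rho(y)$ with $\ve<\rho<d_0$ meets both sets. It then contains an arc in $\Omega$ running from $W^\nu$ to $\partial\Omega$, along which $\psi^\nu$ changes by at least $s$. Thus
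\[
s^2\leq2\pi\rho\int_{\partial B_\rho(y)\cap\Omega}|u^\nu|^2dl .
\]
Dividing by $\rho$ and integrating gives $s^2\log(d_0/\ve)\leq2\pi\mathcal E$, which proves \eqref{far}.

\subsection{Convergence in the eddies}

By \eqref{far} and Lemma \ref{lem:int}, $|\omega^\nu|\leq C\nu^{-2}$ on $W^\nu$. We apply Theorem \ref{thm:scalar} with $Q\leq\nu\mathcal E$, and then the maximum principle inside the circle $E^\nu$. On the fixed ball $B=B_{r/\lambda}(x)$ this gives
\be\label{oscB}
\osc_B\omega^\nu\leq\osc_{E^\nu}\omega^\nu\leq C\nu^{-2}e^{-c/\sqrt\nu}.
\ee
Since $\omega^\nu\to\Delta\psi$ in distributions, it follows that $\Delta\psi$ is constant on $B$ and that $\omega^\nu$ converges to this constant uniformly on $B$. In particular $\psi$ is smooth on $B$. Then $\mu(x,\rho)\to\psi(x)$ as $\rho\to0$, so $\psi(x)\notin\Sigma$, and a neighborhood of $x$ lies in $\mathcal U$. Thus $\mathcal U$ is open, and (ii) and the first part of (i) are proved.

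For (iii), fix $\alpha\in(0,1)$. As $\omega^\nu$ is bounded on $B$, the velocities are bounded in $C^{0,\alpha}_{loc}(B)$. Suppose they are bounded in $C^{k,\alpha}_{loc}(B)$. For $z$ in a compact subset of $B$, the function $f(y)=\omega^\nu(z+\nu y)-\omega^\nu(x)$ solves
\[
\Delta f=u^\nu(z+\nu y)\cdot\nabla f
\]
in the unit ball, with coefficients bounded in $C^{k,\alpha}$. The interior Schauder estimates and \eqref{oscB} bound $\nabla\omega^\nu$ in $C^{k+1}_{loc}(B)$ by $C\nu^{-k-4}e^{-c/\sqrt\nu}$. Consequently $u^\nu$ is bounded in $C^{k+1,\alpha}_{loc}(B)$. By induction these bounds hold for every $k$. They imply $u^\nu\to u$ in $C^\infty_{loc}(B)$ and, after covering $K$ by finitely many balls and decreasing $c$, they give \eqref{gradest}.

\subsection{The complement of the eddies}

By the Poincar\'e and trace inequalities, $\mu(x,r)$ differs from the average of $\psi$ over $B_r(x)$ by at most $C\|\nabla\psi\|_{L^2(B_r(x))}$. Hence $\mu(x,r)\to\psi(x)$ at every Lebesgue point of $\psi$. Since $\Sigma$ is closed, a Lebesgue point belongs to $\mathcal U$ exactly when $\psi(x)\notin\Sigma$. This completes the proof of (i).

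Now let $\Sigma$ be finite. The gradient of a Sobolev function vanishes almost everywhere on each of its level sets, so $u=0$ almost everywhere outside $\mathcal U$. Suppose moreover that $\psi\in C^2(\Omega)$, and consider $x\notin\mathcal U$ with $\omega(x)\neq0$. There is a unit vector $e$ with $\partial_e^2\psi(x)\neq0$. The function $t\mapsto\psi(x+te)$ is strictly convex or strictly concave near $t=0$, so it omits $\Sigma$ for all small $t>0$. These points $x+te$ lie in a single component of $\mathcal U$, and by continuity $\omega(x)$ is the value of $\omega$ on that component. There are only countably many components. Thus $\omega$ is a continuous function with countable range on the connected set $\Omega$, and is constant. \qed

\section{Proof of Theorem \ref{thm:onecell}}\label{sec4}

We omit the superscript $\nu$ until the last step, and write $G=\int_{\partial\Omega}|g|^3dl$.

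\subsection{The localized energy balance}

This time the stream function itself serves as the cutoff. The field $\psi u=\nabla^\perp(\psi^2/2)$ is divergence-free, vanishes on the wall and is orthogonal to $\nabla\psi$. Testing \eqref{bern} with it removes both the Bernoulli term and the inertial term, and leaves
\[
0=\int_\Omega\psi\,\nabla\psi\cdot\nabla\omega\,dx=-\int_\Omega\big(\omega|\nabla\psi|^2+\psi\omega^2\big)dx.
\]
Set $X=\int_\Omega\omega|\nabla\psi|^2dx$ and $Y=\int_\Omega\nabla\psi\cdot\nabla^2\psi\nabla\psi\,dx$. We have just shown that $X=-\int_\Omega\psi\omega^2dx$. Next, multiply the identity
\[
\nabla\cdot\big(\omega\nabla\psi-\nabla^2\psi\nabla\psi\big)=\omega^2-|\nabla u|^2
\]
by $\psi$ and integrate. This gives $Y-X=\int_\Omega\psi(\omega^2-|\nabla u|^2)dx$, and so $Y=-\int_\Omega\psi|\nabla u|^2dx$. Finally, $\psi\geq0$ implies $\partial_{\hat n}\psi=-|g|$ on the wall, whence
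\[
X+2Y=\int_\Omega\nabla\cdot\big(|\nabla\psi|^2\nabla\psi\big)dx=-G.
\]
The three relations together give the identity in \eqref{cubic}.

\subsection{Estimate for the velocity}

Integrating by parts and using this identity, we obtain
\[
\|u\|_{L^4}^4=-\int_\Omega\psi\,\nabla\cdot\big(|\nabla\psi|^2\nabla\psi\big)dx\leq C\int_\Omega\psi|u|^2|\nabla u|\,dx\leq C\|\psi\|_{L^\infty}^{1/2}\|u\|_{L^4}^2G^{1/2}.
\]
Morrey's inequality gives $\|\psi\|_{L^\infty}\leq C_\Omega\|u\|_{L^4}$. Therefore $\|u\|_{L^4}^3\leq C_\Omega G$, which is the inequality in \eqref{cubic}.

\subsection{Convergence to weak Euler}

For $s>0$, choose a smooth function $\chi_s:\Rr\to[0,1]$ with $\chi_s=0$ on $(-\infty,s]$, $\chi_s=1$ on $[2s,\infty)$ and $|\chi_s'|\leq2/s$. By \eqref{cubic},
\[
\|\nabla(\chi_s(\psi)u)\|_{L^2}\leq s^{-1/2}G^{1/2}+2s^{-1}\|u\|_{L^4}^2,
\]
and the right side is bounded uniformly in $\nu$. Since $\min\{\psi,2s\}\leq\sqrt{2s\psi}$, the remaining part of the velocity satisfies
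\[
\|(1-\chi_s(\psi))u\|^2_{L^2}\leq\int_{\{\psi<2s\}}|\nabla\psi|^2dx=-\int_\Omega\min\{\psi,2s\}\,\omega\,dx\leq\big(2s|\Omega|G\big)^{1/2}.
\]
For fixed $s$, the fields $\chi_s(\psi^\nu)u^\nu$ are precompact in $L^2(\Omega)$ by Rellich's theorem. They approximate $u^\nu$ as $s\to0$, uniformly in $\nu$. Hence the family $u^\nu$ is precompact in $L^2(\Omega)$. The stream functions are bounded in $W_0^{1,4}(\Omega)$ and so are precompact in $C(\ol\Omega)$.

Pass to a subsequence along which both converge. For every divergence-free $\varphi\in C_c^\infty(\Omega;\Rr^2)$,
\[
\int_\Omega u\otimes u:\nabla\varphi\,dx=\lim_{\nu\to0}\int_\Omega u^\nu\otimes u^\nu:\nabla\varphi\,dx=-\lim_{\nu\to0}\nu\int_\Omega u^\nu\cdot\Delta\varphi\,dx=0.
\]
As $\psi\in H_0^1(\Omega)$, the limit is a weak steady Euler solution tangent to the wall. The remaining assertions follow from Theorem \ref{thm:limit} with $\Sigma=\{0\}$, because $\psi$ is continuous and nonnegative. \qed

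\end{document}
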